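\documentclass[a4paper,12pt]{scrartcl}

\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\vol}{\,\mathrm{dvol}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
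\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The Calabi problem and the HcscK equations on symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent\textsc{Abstract.} The Hermitian scalar curvature is a moment map on the space of almost complex structures compatible with a symplectic form, and the hyperk\"ahler extension of this moment map gives the HcscK equations. For integrable or toric structures the existence of zeros is obstructed by $K$-stability. We prove that on the whole space there is no obstruction. On any closed symplectic manifold of dimension at least four, every closed $2$-form representing $2\pi c_1$ is the Chern--Ricci form of a smooth compatible almost complex structure. In particular every such manifold carries a compatible metric of constant Hermitian scalar curvature. The HcscK equations are also solvable, near any admissible Higgs field. In each case the solutions are dense in the $C^\kappa$ topology for $\kappa<1/2$, and the regular solutions form a weakly contractible space.
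\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$, and let $\cJ$ be the space of smooth almost complex structures compatible with $\omega$. Each $J\in\cJ$ determines an almost K\"ahler metric $g_J=\omega(\cdot,J\cdot)$ and a Chern connection. The induced curvature on the anticanonical bundle gives the \emph{Chern--Ricci form} $\rho_J$, a closed $2$-form representing $2\pi c_1(M,\omega)$. Its trace $s_J$, defined by
\begin{equation*}
s_J\,\omega^n=n\,\rho_J\wedge\omega^{n-1},
\end{equation*}
is the \emph{Hermitian scalar curvature}. The average $\hat s$ of $s_J$ does not depend on $J$. By the work of Fujiki~\cite{Fujiki} and Donaldson~\cite{Don97}, $s_J-\hat s$ is, up to a constant factor, a moment map for the action of $\Ham(M,\omega)$ on $\cJ$.

The integrable zeros of this moment map are the K\"ahler metrics of constant scalar curvature. Their existence is a question of stability; see~\cite{Trusiani,Liu} for the present state of that theory. Donaldson's calculation does not use integrability, however. This has led to the study of the equations $s_J=\hat s$ and $\rho_J=c\,\omega$ on general symplectic manifolds, see~\cite{AD,Lejmi}. Solutions have been found by deformation~\cite{Lejmi}, by gluing~\cite{Vernier} and on homogeneous spaces~\cite{DellaVedova}, and a weaker problem allowing conformal changes is studied in~\cite{LU}. For toric structures the non-integrable problem has exactly the same obstructions as the K\"ahler one~\cite{Don02,Legendre}. To our knowledge it was not known whether a general symplectic manifold admits a solution of $s_J=\hat s$.

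The same question arises for Donaldson's hyperk\"ahler extension of the moment map~\cite{Don03}, which Scarpa and Stoppa constructed in all dimensions~\cite{SS1}. Its zeros are the solutions of the \emph{HcscK equations}, an analogue of Hitchin's equations in which $J$ is coupled to a Higgs field $\alpha\in T^*_J\cJ$. In~\cite{SS2} the same authors study torus-invariant solutions. They solve the equations for small Higgs fields on abelian varieties and on uniformly $K$-stable toric surfaces, and they prove that uniform $K$-stability is necessary on toric manifolds. Further perturbative results are due to Scarpa~\cite{Scarpa}.

\medbreak

In this paper we determine the images of both moment maps. \emph{From now on we assume $n\geq2$.}

\subsection{The Chern--Ricci form}

Our main result is a symplectic counterpart of the Calabi conjecture. In Yau's theorem~\cite{Yau} the complex structure is fixed and the K\"ahler form varies. Here the symplectic form is fixed and $J$ varies in $\cJ$.

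\begin{theorem}\label{thm:calabi}
Every closed $2$-form $\rho$ representing $2\pi c_1(M,\omega)$ is the Chern--Ricci form of some $J\in\cJ$. More precisely, for any $J_0\in\cJ$ there is a sequence $J_i\in\cJ$ with
\begin{equation*}
\rho_{J_i}=\rho
\end{equation*}
which is bounded in $C^{1/2}$ and converges to $J_0$ in $C^\kappa$ for every $\kappa<1/2$.
\end{theorem}

\begin{corollary}\label{cor:scalar}
Every smooth function with average $\hat s$ is the Hermitian scalar curvature of some $J\in\cJ$. In particular $(M,\omega)$ admits a compatible metric of constant Hermitian scalar curvature. If $2\pi c_1(M,\omega)=c\,[\omega]$ for some $c\in\R$, there is $J\in\cJ$ with $\rho_J=c\,\omega$.
\end{corollary}

For example, every closed symplectic manifold with $c_1=0$ in real cohomology is Chern--Ricci flat for a suitable $J$. The blow-up of $\mathbb{CP}^2$ at a point has no K\"ahler--Einstein metric, but its anticanonical symplectic form is compatible with a solution of $\rho_J=\omega$.

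The exponent $1/2$ in Theorem~\ref{thm:calabi} cannot be increased.

\begin{proposition}\label{prop:sharp}
If $J_i,J\in\cJ$ and $J_i\to J$ in $C^\kappa$ for some $\kappa>1/2$, then $\rho_{J_i}\to\rho_J$ as currents.
\end{proposition}

\subsection{The HcscK equations}

Let $\cU\subset T^*\cJ$ be the set of \emph{admissible} pairs $\sigma=(J,\alpha)$, those for which $\alpha\bar\alpha$ has spectral radius less than $1$ at every point. As in~\cite{SS2}, no integrability condition is imposed on $\alpha$. The set $\cU$ carries a formal hyperk\"ahler structure $(I_1,I_2,I_3)$ and a hyperk\"ahler moment map
\begin{equation*}
\mm=(\mm_1,\mm_2,\mm_3)\colon\cU\to C^\infty_0(M,\R^3),
\end{equation*}
where the subscript $0$ denotes zero average. We recall the construction in Section~\ref{sec:hcsck}. The HcscK equations are $\mm(J,\alpha)=0$.

\begin{theorem}\label{thm:hcsck}
For every $f\in C^\infty_0(M,\R^3)$ and every $\sigma_0\in\cU$ there is a sequence $\sigma_i\in\cU$ with $\mm(\sigma_i)=f$ which converges to $\sigma_0$ in $C^\kappa$ for every $\kappa<1/2$. In particular the solutions of the HcscK equations are $C^\kappa$-dense in $\cU$.
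\end{theorem}

\begin{remark}\label{rmk:limits}
The structures that we construct are smooth, but in general they are not integrable, and our results do not address the cscK or HcscK problems on a fixed complex manifold. Nor do they preserve symmetry. On a toric manifold that is not uniformly $K$-stable, no toric pair solves the HcscK equations, by~\cite[Theorem~1.16]{SS2}. Nevertheless every admissible toric pair is a uniform limit of solutions.
\end{remark}

\subsection{The space of solutions}

We call $J\in\cJ$ \emph{regular} if there is no nonzero divergence-free vector field $V$ such that $\Lie_VJ$ is $g_J$-skew. We call $\sigma\in\cU$ \emph{regular} if there is no nonzero triple $(V_1,V_2,V_3)$ of symplectic vector fields with $\sum_aI_a\Lie_{V_a}\sigma=0$. These conditions express the surjectivity of the linear operators that appear in the proofs. The stabiliser of a regular point in $\Symp(M,\omega)$ is a compact group of isometries with trivial Lie algebra, so it is finite. The solutions constructed in Theorems~\ref{thm:calabi} and~\ref{thm:hcsck} are regular.

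\begin{theorem}\label{thm:homotopy}
In the $C^\infty$ topology, each of the following spaces is nonempty and weakly contractible:
\begin{enumerate}
\item[(i)] the regular solutions of $\rho_J=\rho$, for a closed form $\rho\in2\pi c_1(M,\omega)$;
\item[(ii)] the regular solutions of $s_J=f$, for a smooth function $f$ with average $\hat s$;
\item[(iii)] the regular solutions of $\mm(J,\alpha)=f$, for $f\in C^\infty_0(M,\R^3)$.
\end{enumerate}
\end{theorem}

Thus the regular parts of the Donaldson--Fujiki reduction and of its hyperk\"ahler extension, taken as homotopy quotients, both have the weak homotopy type of the classifying space $B\Ham(M,\omega)$.

\bigbreak

All these theorems follow from one existence result for underdetermined first order systems, Theorem~\ref{thm:abstract}. The mechanism is as follows. Take a function $\phi$ and rotate $J$, with phase $\lambda\phi$ and amplitude $\lambda^{-1/2}r$, in a complex direction orthogonal to $\nabla\phi$. This requires $n\geq2$. For large $\lambda$ the linear part of the change in the connection on the anticanonical bundle is small, while the quadratic part is a multiple of $r^2d\phi$. Every $1$-form is a finite sum of such terms. The corresponding change in $s_J$ is a multiple of the Poisson bracket $\{r^2,\phi\}$. This bracket vanishes for invariant functions on a toric manifold, which is why the mechanism is absent in~\cite{SS2}.

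The oscillations are modelled on Nash's twists~\cite{Nash}, which are at the origin of convex integration~\cite{Gromov}. The main difficulty is to pass from approximate solutions to exact \emph{smooth} ones, because the linearised operator has coefficients of size $\lambda^{1/2}$. We let a single unknown control both the amplitudes of the twists and a correction in the image of an adjoint operator. The system then becomes elliptic with a large zeroth order term, and can be solved by a contraction. This step borrows from G\"unther's approach to isometric embeddings~\cite{Gunther} and from the use of adjoint operators by Fischer and Marsden~\cite{FM}. Related phenomena are Lohkamp's density theorems for Riemannian curvature inequalities~\cite{Lohkamp} and the H\"older thresholds for isometric embeddings~\cite{CDS}.

Section~\ref{sec:abstract} contains the analysis. In Section~\ref{sec:ricci} we apply it to the Chern--Ricci form and prove Theorem~\ref{thm:calabi}, Corollary~\ref{cor:scalar} and Proposition~\ref{prop:sharp}. Theorem~\ref{thm:hcsck} is proved in Section~\ref{sec:hcsck}, and Theorem~\ref{thm:homotopy} in Section~\ref{sec:homotopy}.

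\section{An existence theorem for first order systems}\label{sec:abstract}

In this Section $M$ can be any closed Riemannian manifold. Let $E$ and $H$ be real vector bundles on $M$, with metrics and metric connections, denoted by $D$. We consider operators from sections of $E$ to sections of $H$ of the form
\begin{equation}\label{eq:quasilinear}
F(S)=a(x,S)[DS]+b(x,S),\qquad b(x,0)=0.
\end{equation}
Here $a(x,S)\colon T^*_xM\otimes E_x\to H_x$ is linear, and $a$, $b$ are smooth in a neighbourhood of the zero section of $E$. Taylor's formula gives
\begin{equation}\label{eq:taylor}
F(S)=LS+Q(S,DS)+R(S).
\end{equation}
The linearisation $L$ has symbol $\ell(\xi)A=a(x,0)[\xi\otimes A]$. The bilinear bundle map $Q$ is the derivative of $a$ along the fibres at $S=0$. The remainder has the form
\begin{equation*}
R(S)=a_2(x,S)[S,S,DS]+b_2(x,S)[S,S],
\end{equation*}
with $a_2$, $b_2$ smooth, and multilinear in the bracketed arguments. For $\xi\in T^*_xM$ and $A,B\in E_x$ we set
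\begin{equation*}
q(\xi,A,B)=\tfrac12\bigl(Q(A,\xi\otimes B)-Q(B,\xi\otimes A)\bigr)\in H_x.
\end{equation*}
Neither $\ell$ nor $q$ depends on the connection.

\begin{definition}
The operator $F$ is \emph{flexible} if at every $x\in M$:
\begin{enumerate}
\item[(F1)] $\ell(\xi)\colon E_x\to H_x$ is onto for all $\xi\neq0$;
\item[(F2)] the vectors $q(\xi,A,B)$, with $\xi\neq0$ and $A,B\in\ker\ell(\xi)$, span $H_x$.
\end{enumerate}
\end{definition}

Families of sections and of operators will be parametrised by a compact metric space $P$. Their continuity always refers to the $C^\infty$ topology on the sections and on the coefficients $a$, $b$. We fix the H\"older exponent $\gamma=1/30$.

\begin{theorem}\label{thm:abstract}
Let $F_p$, $p\in P$, be a continuous family of flexible operators, and let $\beta_p$ be a continuous family of smooth sections of $H$. Let $P_0\subset P$ be a closed set, possibly empty, such that $L_p\colon\Gamma(E)\to\Gamma(H)$ is onto for $p\in P_0$, and put
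\begin{equation*}
K=(P\times\{1\})\cup(P_0\times[0,1]).
\end{equation*}
There is a constant $C$ such that, for every sufficiently large $\lambda$, there is a continuous family of smooth sections $S_{p,t}$ of $E$, $(p,t)\in K$, with the following properties:
\begin{enumerate}
\item[(i)] $F_p(S_{p,t})=t^2\beta_p$, and $S_{p,0}=0$ for $p\in P_0$;
\item[(ii)] $|S_{p,t}|\leq C\lambda^{-1/2}$ and $|DS_{p,t}|\leq C\lambda^{1/2}$;
\item[(iii)] the linearisation of $F_p$ at $S_{p,t}$ maps $C^{1,\gamma}$ onto $C^{0,\gamma}$.
\end{enumerate}
\end{theorem}

For the existence theorems it is enough to take $P$ to be a point and $P_0$ empty, so that $t=1$. The general case is used only in Section~\ref{sec:homotopy}. By interpolation, (ii) implies
\begin{equation}\label{eq:interpolation}
\norm{S_{p,t}}_{C^\kappa}\leq C\lambda^{\kappa-1/2},\qquad0<\kappa<1.
\end{equation}

In the proof we omit $p$ from the notation. Constants denoted by $C$ are independent of $(p,t)\in K$ and of $\lambda\geq1$. We use the parameters
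\begin{equation}\label{eq:parameters}
\mu=\lambda^{2/3},\qquad\nu=t\mu,\qquad m=\max\{1,\nu\},\qquad\tau=m/\mu,
\end{equation}
so that $t\leq\tau\leq1$ and $m=\tau\lambda^{2/3}\leq\lambda$. We write $\norm{\cdot}$ for the $C^{0,\gamma}$ norm, and for a section $Y$ of $H$ we set
\begin{equation*}
\norm{Y}_*=\norm{Y}+m^{-1}\norm{DY}+m^{-2}\norm{D^2Y}.
\end{equation*}

\subsection{A resolvent estimate}

\begin{lemma}\label{lem:resolvent}
For $(p,t)\in K$ the operator $LL^*+\nu^2\colon C^{2,\gamma}\to C^{0,\gamma}$ is invertible, and
\begin{equation*}
\norm{(LL^*+\nu^2)^{-1}e}_*\leq C\,m^{\gamma-2}\norm{e}.
\end{equation*}
\end{lemma}

\begin{proof}
By (F1) the operator $LL^*$ is elliptic, and it is self-adjoint and nonnegative. For $(p,t)\in K$ either $\nu\geq1$, or $p\in P_0$ and $L^*$ is injective. Hence $LL^*+\nu^2$ is invertible. When $\nu$ stays bounded, the estimate follows from the compactness of the corresponding set of pairs $(p,\nu)$.

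For large $\nu$ we use the norm $\norm{u}'=\sup|u|+\nu^{-\gamma}[u]_\gamma$, which corresponds to dilating distances by $\nu$. Let $(LL^*+\nu^2)Y=e$. The Schauder estimates for elliptic systems~\cite{DN}, applied on balls of radius comparable to $\nu^{-1}$, give
\begin{equation}\label{eq:schauder}
\norm{Y}'+\nu^{-1}\norm{DY}'+\nu^{-2}\norm{D^2Y}'\leq C\bigl(\nu^{-2}\norm{e}'+\sup|Y|\bigr).
\end{equation}
We claim that $\sup|Y|\leq C\nu^{-2}\norm{e}'$ for large $\nu$. Otherwise there are sequences with $\nu_i\to\infty$, $\sup|Y_i|=|Y_i(x_i)|=1$ and $\nu_i^{-2}\norm{e_i}'\to0$. We may assume that $(x_i,p_i)$ converges. Dilate normal coordinates at $x_i$ by $\nu_i$. By~\eqref{eq:schauder}, a subsequence of $Y_i$ converges in $C^2_{\mathrm{loc}}$ to a nonzero bounded solution of the constant coefficient system with Fourier multiplier $\ell(\xi)\ell(\xi)^*+1$. This multiplier has a smooth inverse with bounded derivatives, so the system has no nonzero tempered solution. This proves the claim. The lemma now follows from~\eqref{eq:schauder} and $\norm{u}'\leq\norm{u}\leq\nu^\gamma\norm{u}'$.
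\end{proof}

\subsection{Oscillating profiles}

For $\xi\neq0$ let $\ell(\xi)^+=\ell(\xi)^*\bigl(\ell(\xi)\ell(\xi)^*\bigr)^{-1}$. This is a right inverse of $\ell(\xi)$, smooth and odd in $\xi$.

\begin{lemma}\label{lem:blocks}
There are functions $\phi_1,\dots,\phi_N\in C^\infty(M)$, closed sets $\Sigma_j\subset M\times P$, and continuous families of smooth sections $A_j$, $B_j$ of $E$ vanishing outside $\Sigma_j$, such that:
\begin{enumerate}
\item[(a)] $\ell(d\phi_j)A_j=\ell(d\phi_j)B_j=0$;
\item[(b)] $d\phi_j\neq0$ on $\Sigma_j$, and $|d\phi_j|\neq|d\phi_k|$ on $\Sigma_j\cap\Sigma_k$ for $j\neq k$;
\item[(c)] the sections $q_j=q(d\phi_j,A_j,B_j)$ span $H$ at every point of $M\times P$, and $\sum_jq_j=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a point $(x,p)$, use (F2) to choose finitely many triples $(\xi,A,B)$ such that the vectors $q(\xi,A,B)$ span $H_x$. Write each $\xi$ as $d\phi(x)$ with $\phi\in C^\infty(M)$. Extend $A$, $B$ arbitrarily and apply the projection $1-\ell(d\phi)^+\ell(d\phi)$. On a neighbourhood of $(x,p)$ we obtain sections of $\ker\ell(d\phi)$ for which the spanning property still holds. Multiply them by a cutoff function that equals $1$ near $(x,p)$ and is supported where $d\phi\neq0$. By compactness, finitely many of the resulting triples $(\phi_j,A_j,B_j)$ have the spanning property on all of $M\times P$. We take $\Sigma_j$ to be the support of the corresponding cutoff.

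Next add to the list the triples $(\phi_j,B_j,A_j)$. Since $q$ is antisymmetric in its last two arguments, this makes $\sum_jq_j=0$. Finally, for a constant $k_j>0$, the substitution
\begin{equation*}
(\phi_j,A_j,B_j)\mapsto(k_j\phi_j,\,k_j^{-1/2}A_j,\,k_j^{-1/2}B_j)
\end{equation*}
does not change $q_j$. Choosing the $k_j$ inductively we can arrange that $\min_{\Sigma_j}|d\phi_j|>\max_{\Sigma_k}|d\phi_k|$ for $j>k$. This gives (b).
\end{proof}

By (c), the endomorphism $G=\sum_j\langle\cdot,q_j\rangle q_j$ of $H$ is invertible. For $Y\in H$ with $|Y|\leq2$ set
\begin{equation*}
r_j(x,Y)=\bigl(C_0+\langle G^{-1}(\beta+Y),q_j\rangle\bigr)^{1/2},
\end{equation*}
where the constant $C_0$ is so large that the radicand is at least $1$. Since $\sum_jq_j=0$ we have
\begin{equation}\label{eq:amplitudes}
\sum_jr_j(x,Y)^2q_j=\beta+Y.
\end{equation}

From now on $Y$ is a section of $H$ with $\norm{Y}_*\leq1$. For $w\in\{0,1,2\}$, a \emph{profile of weight $w$} is a bundle-valued expression $U(x,Y,DY,D^2Y,\theta)$ of the following kind. It is a trigonometric polynomial in $\theta\in(\R/2\pi\mathbb{Z})^N$ and a polynomial in $DY$, $D^2Y$. Each monomial contains at most $w$ derivatives in total. The coefficients are smooth in $(x,Y)$, continuous in $p$, and independent of $t$ and $\lambda$.

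We regard a profile as a section over $M$ by substituting $\theta_j=\lambda\phi_j(x)$. For an $E$-valued profile of weight $w\leq1$ the chain rule gives
\begin{equation}\label{eq:chain}
DU=\lambda\,\partial U+D'U,\qquad LU=\lambda\,\ell\partial U+L'U,
\end{equation}
where
\begin{equation*}
\partial U=\sum_jd\phi_j\otimes\partial_{\theta_j}U,\qquad\ell\partial U=\sum_j\ell(d\phi_j)\,\partial_{\theta_j}U,
\end{equation*}
and $D'U$, $L'U$ are computed with $\theta$ held fixed. The profiles $\partial U$ and $\ell\partial U$ have weight $w$, while $D'U$ and $L'U$ have weight $w+1$.

An $H$-valued profile $U=\sum_kU_ke^{\I k\cdot\theta}$ is \emph{nonresonant} if each $U_k$ vanishes outside a closed subset of $M\times P$ on which $k\cdot d\phi=\sum_jk_j\,d\phi_j$ has no zeros. In this case
\begin{equation*}
\cI U=-\I\sum_k\ell(k\cdot d\phi)^+U_k\,e^{\I k\cdot\theta}
\end{equation*}
is a real $E$-valued profile of the same weight, and $\ell\partial\,\cI U=U$.

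The leading profile is
\begin{equation*}
W=\sum_jr_j(x,Y)\,(A_j\cos\theta_j+B_j\sin\theta_j).
\end{equation*}
It has weight $0$, and $\ell\partial W=0$ by (a). The profile $L'W$ contains only the modes $\pm\theta_j$, with coefficients supported in $\Sigma_j$. It is therefore nonresonant by (b).

The average of $Q(W,\partial W)$ over $\theta$ is $\sum_jr_j^2q_j$. So by~\eqref{eq:amplitudes} we can write
\begin{equation}\label{eq:quadratic}
Q(W,\partial W)=\beta+Y+U_0.
\end{equation}
Here $U_0$ has weight $0$. It contains only the modes $\pm2\theta_j$, supported in $\Sigma_j$, and the modes $\pm\theta_j\pm\theta_k$ with $j\neq k$, supported in $\Sigma_j\cap\Sigma_k$. Hence $U_0$ is also nonresonant by (b). We define two correctors,
\begin{equation*}
W_1=-\cI(L'W),\qquad W_2=-\cI U_0,
\end{equation*}
of weights $1$ and $0$ respectively.

\subsection{The fixed point argument}

We look for a solution of the form $S=S(Y)=S_0+S_1$, where
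\begin{equation}\label{eq:ansatz}
S_0=t\lambda^{-1/2}W,\qquad S_1=t\lambda^{-3/2}W_1+t^2\lambda^{-1}W_2+\mu^{-2}L^*Y.
\end{equation}
By~\eqref{eq:chain}, \eqref{eq:quadratic} and the definition of the correctors,
\begin{align*}
LS&=t\lambda^{-3/2}L'W_1-t^2U_0+t^2\lambda^{-1}L'W_2+\mu^{-2}LL^*Y,\\
Q(S_0,DS_0)&=t^2(\beta+Y+U_0)+t^2\lambda^{-1}Q(W,D'W).
\end{align*}
Substituting in~\eqref{eq:taylor} we obtain the exact identity
\begin{equation}\label{eq:identity}
F(S(Y))-t^2\beta=\mu^{-2}(LL^*+\nu^2)Y+\cE(Y),
\end{equation}
with
\begin{equation}\label{eq:error}
\begin{split}
\cE(Y)={}&t\lambda^{-3/2}L'W_1+t^2\lambda^{-1}\bigl(L'W_2+Q(W,D'W)\bigr)\\
&+Q(S_0,DS_1)+Q(S_1,DS)+R(S).
\end{split}
\end{equation}

\begin{lemma}\label{lem:error}
If $\lambda$ is large, $\norm{Y}_*\leq1$ and $\norm{\dot Y}_*\leq1$, then $F(S(Y))$ is defined and
\begin{equation*}
\norm{\cE(Y)}+\norm{d\cE_Y(\dot Y)}\leq C\tau^2\lambda^{3\gamma-1/6}.
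\end{equation*}
\end{lemma}

\begin{proof}
For a section $u$ depending on $Y$ and a number $\epsilon>0$, write $u\prec\epsilon$ if
\begin{equation*}
\norm{u(Y)}+\norm{du_Y(\dot Y)}\leq C\lambda^\gamma\epsilon\qquad\text{whenever }\norm{Y}_*,\ \norm{\dot Y}_*\leq1.
\end{equation*}
The space $C^{0,\gamma}$ is a Banach algebra, smooth functions of $(x,Y)$ are bounded in it, and $\norm{e^{\I\lambda k\cdot\phi}}\leq C\lambda^\gamma$ for each fixed $k$. Hence a profile $U$ of weight $w$ satisfies $U\prec m^w$. If $w\leq1$ then also $DU\prec\lambda m^w$, by~\eqref{eq:chain} and $m\leq\lambda$. Since $L^*Y$ does not depend on $\theta$, we have $L^*Y\prec m$ and $DL^*Y\prec m^2$. It follows that
\begin{equation*}
S_1\prec t\lambda^{-3/2}m+t^2\lambda^{-1}+\mu^{-2}m,\qquad DS_1\prec t\lambda^{-1/2}m+t^2+\mu^{-2}m^2.
\end{equation*}
Using $t\leq\tau\leq1$ and $m=\tau\lambda^{2/3}$ we find
\begin{equation}\label{eq:sizes}
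S_0\prec\tau\lambda^{-1/2},\quad DS_0\prec\tau\lambda^{1/2},\quad S_1\prec\tau\lambda^{-2/3},\quad DS_1\prec\tau\lambda^{1/6}.
\end{equation}
In particular $\norm{S}$ is small for large $\lambda$. So $F(S)$ is defined, and $a_2(x,S)$, $b_2(x,S)$ are bounded in $C^{0,\gamma}$ together with their derivatives in $S$.

Each of the five terms in~\eqref{eq:error} involves at most three factors estimated by $\prec$. Up to the factor $C\lambda^{3\gamma}$, these terms and their derivatives in $Y$ are therefore bounded respectively by
\begin{gather*}
t\lambda^{-3/2}m^2\leq\tau^2\lambda^{-1/6},\qquad t^2\lambda^{-1}m\leq\tau^2\lambda^{-1/3},\\
\tau^2\lambda^{-1/3},\qquad\tau^2\lambda^{-1/6},\qquad\tau^2\lambda^{-1/2}.
\end{gather*}
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
Set $T(Y)=-\mu^2(LL^*+\nu^2)^{-1}\cE(Y)$. Then~\eqref{eq:identity} becomes
\begin{equation}\label{eq:fixed}
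F(S(Y))-t^2\beta=\mu^{-2}(LL^*+\nu^2)\bigl(Y-T(Y)\bigr).
\end{equation}
By Lemmas~\ref{lem:resolvent} and~\ref{lem:error}, for $\norm{Y}_*,\norm{\dot Y}_*\leq1$ we have
\begin{equation*}
\norm{T(Y)}_*+\norm{dT_Y(\dot Y)}_*\leq C\mu^2m^{\gamma-2}\tau^2\lambda^{3\gamma-1/6}\leq C\lambda^{4\gamma-1/6}=C\lambda^{-1/30}.
\end{equation*}
For large $\lambda$, the map $T$ is thus a contraction of the ball $\norm{Y}_*\leq1$ in $C^{2,\gamma}$. Let $Y_{p,t}$ be its unique fixed point and put $S_{p,t}=S(Y_{p,t})$. By~\eqref{eq:fixed} we have $F(S_{p,t})=t^2\beta$. When $t=0$ we have $S(0)=0$ and $\cE(0)=0$, so the fixed point is $Y=0$. This proves (i).

The factor $\lambda^\gamma$ in~\eqref{eq:sizes} comes only from the H\"older seminorms of the phases. It is absent from the supremum norms, which gives (ii). The derivative of the right hand side of~\eqref{eq:fixed} with respect to $Y$ is an isomorphism $C^{2,\gamma}\to C^{0,\gamma}$. By the chain rule this implies (iii).

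It remains to prove smoothness and continuity. The fixed point solves
\begin{equation}\label{eq:system}
LL^*Y+\nu^2Y+\mu^2\cE(Y)=0.
\end{equation}
The expression $\cE(Y)$ is affine in $D^2Y$, with coefficients that are smooth functions of $(x,Y,DY)$. Second derivatives of $Y$ occur only in $L'W_1$ and in $DS_1$. So the coefficient of $D^2Y$ in $\mu^2\cE(Y)$ is bounded by
\begin{equation*}
C\mu^2\bigl(\lambda^{-3/2}+|S|\,(\lambda^{-3/2}+\mu^{-2})\bigr)\leq C\lambda^{-1/6}.
\end{equation*}
Hence, for large $\lambda$, \eqref{eq:system} is a quasilinear system that is uniformly elliptic along the solution. Fix such a $\lambda$. Schauder theory shows that $Y_{p,t}$ is smooth, with bounds in every $C^k$ that are uniform on $K$. If $(p_i,t_i)\to(p,t)$, every subsequence of $Y_{p_i,t_i}$ then has a further subsequence converging in $C^\infty$. The limit solves~\eqref{eq:system} for $(p,t)$ and satisfies $\norm{Y}_*\leq1$, so it equals $Y_{p,t}$. Therefore $Y_{p,t}$ and $S_{p,t}$ depend continuously on $(p,t)$.
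\end{proof}

\section{Prescribing the Chern--Ricci form}\label{sec:ricci}

We return to the symplectic manifold $(M,\omega)$ and write $\mathrm{dvol}=\omega^n/n!$. In this Section we express a primitive of the change in $\rho_J$ as an operator of the form~\eqref{eq:quasilinear}, and check that it is flexible.

Let $D$ be a torsion-free connection on $TM$ preserving $\mathrm{dvol}$. For an endomorphism $T$ of $TM$, define a $1$-form by $(\Div T)(u)=\Tr\bigl(v\mapsto(D_vT)u\bigr)$. For every vector field $V$ we have
\begin{equation}\label{eq:parts}
\int_M(\Div T)(V)\vol=-\int_M\Tr(T\circ DV)\vol.
\end{equation}
The tangent space $T_J\cJ$ consists of the sections of the bundle $E_J$ of $g_J$-symmetric endomorphisms that anticommute with $J$. For $\dot J\in T_J\cJ$ consider, following~\cite{GST}, the $1$-form
\begin{equation*}
\Lambda(J,\dot J)(u)=(\Div\dot J)(u)+\tfrac12\Tr(\dot JJD_uJ).
\end{equation*}
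Since $\Lie_VJ=D_VJ-[DV,J]$ and $J\dot JJ=\dot J$, equation~\eqref{eq:parts} gives
\begin{equation}\label{eq:duality}
\int_M\Lambda(J,\dot J)(V)\vol=\frac12\int_M\Tr(\dot JJ\Lie_VJ)\vol.
\end{equation}
In particular $\Lambda$ does not depend on $D$. If $D$ is the Levi-Civita connection of $g_J$, then $\dot JJ$ is symmetric and $D_uJ$ is skew, so $\Lambda(J,\dot J)$ is just the divergence of $\dot J$.

We use the standard formula for the variation of the Chern--Ricci form, which underlies the moment map interpretation of $s_J$ (see~\cite{Don97,AD,GST}). Along any smooth path $J_t$ in $\cJ$,
\begin{equation}\label{eq:variation}
\frac{d}{dt}\rho_{J_t}=\frac12\,d\Lambda(J_t,\dot J_t).
\end{equation}

Fix $J\in\cJ$. The map $S\mapsto Je^S$ is a bijection from $\Gamma(E_J)$ to $\cJ$. Along the path $J_t=Je^{tS}$ we have $\dot J_tJ_t=S$. Integrating~\eqref{eq:variation} along this path gives
\begin{equation}\label{eq:primitive}
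2\,(\rho_{Je^S}-\rho_J)=dF_J(S),
\end{equation}
where
\begin{equation}\label{eq:FJ}
F_J(S)=\int_0^1\Lambda(J_t,\dot J_t)\,dt=\Div(Je^S-J)+\frac12\int_0^1\Tr\bigl(S\,D(Je^{tS})\bigr)\,dt.
\end{equation}
It is convenient to include an exact term. We define an operator from sections of $E_J\oplus\R$ to $1$-forms by
\begin{equation*}
\mathbf F_J(S,\psi)=F_J(S)+d\psi.
\end{equation*}

\begin{lemma}\label{lem:ricciflex}
The operator $\mathbf F_J$ is flexible.
\end{lemma}

\begin{proof}
The operator $\mathbf F_J$ has the form~\eqref{eq:quasilinear}. It is enough to check (F1) and (F2) on the summand $E_J$. Expanding~\eqref{eq:FJ} to second order we find
\begin{equation*}
\ell(\xi)B=\xi\circ JB,\qquad Q(A,\xi\otimes B)=\tfrac12\,\xi\circ J(AB+BA)+\tfrac14\Tr(AJB)\,\xi.
\end{equation*}
The first term of $Q$ is symmetric in $A$, $B$ and the second is antisymmetric. Hence
\begin{equation*}
q(\xi,A,B)=\tfrac14\Tr(AJB)\,\xi.
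\end{equation*}

Let $\xi\neq0$, and choose a unitary basis of $(T_xM,J,g_J)$ whose first vector is a multiple of $\xi^\sharp$. The elements of $E_J$ at $x$ are the maps $z\mapsto\mathsf B\bar z$, with $\mathsf B$ a complex symmetric $n\times n$ matrix. Since $JB$ is symmetric, $\ell(\xi)B$ is the covector dual to $JB\xi^\sharp$. So $\ell(\xi)$ reads off the first column of $\mathsf B$, up to a nonzero factor. This proves (F1).

The kernel of $\ell(\xi)$ consists of the matrices whose first row and column vanish. It is invariant under $A\mapsto JA$, and it is nonzero because $n\geq2$. For $A\neq0$ in this kernel,
\begin{equation*}
q(\xi,A,-JA)=\tfrac14\Tr(A^2)\,\xi
\end{equation*}
is a positive multiple of $\xi$. As $\xi$ is arbitrary, (F2) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:calabi}]
The forms $\rho$ and $\rho_{J_0}$ are cohomologous, so $2(\rho-\rho_{J_0})=d\beta$ for a smooth $1$-form $\beta$. By Theorem~\ref{thm:abstract} and Lemma~\ref{lem:ricciflex}, for all large $\lambda$ there is a smooth solution $(S_\lambda,\psi_\lambda)$ of $\mathbf F_{J_0}(S_\lambda,\psi_\lambda)=\beta$ satisfying~\eqref{eq:interpolation}. By~\eqref{eq:primitive}, the Chern--Ricci form of $J_0e^{S_\lambda}$ is $\rho$. The statements about convergence follow from~\eqref{eq:interpolation} as $\lambda\to\infty$.
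\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:scalar}]
Let $f$ have average $\hat s$ and fix $J_0\in\cJ$. The form $(f-s_{J_0})\,\omega^n$ is exact, and the wedge product with $\omega^{n-1}$ is an isomorphism from $1$-forms to $(2n-1)$-forms. So there is a $1$-form $\beta$ with
\begin{equation*}
(f-s_{J_0})\,\omega^n=n\,d\beta\wedge\omega^{n-1}.
\end{equation*}
Apply Theorem~\ref{thm:calabi} to $\rho=\rho_{J_0}+d\beta$. For the last statement take $\rho=c\,\omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Write $J_i=Je^{S_i}$, so that $S_i\to0$ in $C^\kappa$. The first term on the right of~\eqref{eq:FJ} tends to zero as a distribution. Since $\kappa>1/2$, the space $C^\kappa$ embeds continuously in the Sobolev space $H^{1/2}$. Thus $S_i\to0$ in $H^{1/2}$, while $D(Je^{tS_i})$ is bounded in $H^{-1/2}$ uniformly in $t$. So the second term also tends to zero as a distribution, and we conclude by~\eqref{eq:primitive}.
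\end{proof}

\section{Solutions of the HcscK system}\label{sec:hcsck}

In this Section we prove Theorem~\ref{thm:hcsck}. We will not need the explicit form of the equations, only their description as moment maps on a space of sections, in the setting of~\cite{Don03}.

Let $\cN\subset T^*\bigl(\Sp(2n,\R)/\operatorname{U}(n)\bigr)$ be the neighbourhood of the zero section defined by the bound on the spectral radius. It is fibrewise star-shaped, and its quaternionic dimension is $n(n+1)/2$. By Biquard and Gauduchon~\cite{BG}, it carries an $\Sp(2n,\R)$-invariant hyperk\"ahler structure $(g_\cN,I_1,I_2,I_3)$. We write $\Omega_a=g_\cN(I_a\cdot,\cdot)$ for the three K\"ahler forms. The space $\cU$ is the space of sections of the bundle with fibre $\cN$ associated with the symplectic frame bundle of $M$.

The functions $\mm_a$ are the real moment map and the real and imaginary parts of the complex moment map of~\cite[Theorem~1.2]{SS1}. After multiplying them by nonzero constants, they satisfy
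\begin{equation}\label{eq:momentmap}
\frac{d}{dt}\int_M\mm_a(\sigma_t)\,h\vol=\int_M\Omega_a(\Lie_{X_h}\sigma_t,\dot\sigma_t)\vol
\end{equation}
for every smooth path $\sigma_t$ in $\cU$ and every $h\in C^\infty(M)$, where $\iota_{X_h}\omega=dh$.

\subsection{Reduction to a first order system}

As $\Sp(2n,\R)$ is semisimple, there are equivariant moment maps $\Phi_a\colon\cN\to\mathfrak{sp}(2n,\R)$. We normalise them by
\begin{equation}\label{eq:fibremm}
\Omega_a(\zeta\cdot y,\dot y)=\Tr\bigl(d\Phi_a(\dot y)\,\zeta\bigr),\qquad\zeta\in\mathfrak{sp}(2n,\R),\quad\dot y\in T_y\cN,
\end{equation}
where $\zeta\cdot y$ is the infinitesimal action. For $\sigma\in\cU$, each $\Phi_a(\sigma)$ is an endomorphism of $TM$.

Let $D$ be a torsion-free connection with $D\omega=0$. If $V$ is a symplectic vector field, then $DV$ is a section of $\mathfrak{sp}(TM)$ and $\Lie_V\sigma=D_V\sigma-(DV)\cdot\sigma$. From~\eqref{eq:parts} and~\eqref{eq:fibremm} we get
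\begin{equation}\label{eq:duality2}
\int_M\Omega_a(\Lie_V\sigma,\dot\sigma)\vol=\int_M\Bigl(\Div\bigl(d\Phi_a(\dot\sigma)\bigr)(V)+\Omega_a(D_V\sigma,\dot\sigma)\Bigr)\vol.
\end{equation}

Fix $\sigma\in\cU$ and let $E_\sigma$ be the pullback by $\sigma$ of the vertical tangent bundle. For a small section $S$ of $E_\sigma$ put $\sigma_t=\exp_\sigma(tS)$, using the exponential map of the fibres. Define $1$-forms
\begin{equation}\label{eq:Fa}
F_a(S)=\Div\bigl(\Phi_a(\sigma_1)-\Phi_a(\sigma)\bigr)+\int_0^1\Omega_a(D\sigma_t,\dot\sigma_t)\,dt.
\end{equation}
Integrating~\eqref{eq:momentmap} and~\eqref{eq:duality2} in $t$ gives
\begin{equation}\label{eq:primitive2}
\int_M\bigl(\mm_a(\exp_\sigma S)-\mm_a(\sigma)\bigr)h\vol=\int_MF_a(S)(X_h)\vol.
\end{equation}

Now fix an auxiliary $J_*\in\cJ$, and use $g_{J_*}$ to define $d^*$, $\sharp$ and pointwise inner products of forms. For a $1$-form $\chi$ we have $\chi(J_*V)=\langle\chi,\iota_V\omega\rangle$. So for a $2$-form $Z$,
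\begin{equation}\label{eq:gauge}
\int_M(d^*Z)(J_*V)\vol=\int_M\langle Z,d\iota_V\omega\rangle\vol.
\end{equation}
This vanishes for all $Z$ if and only if $V$ is symplectic. Hence we may add $(d^*Z)\circ J_*$ to $F_a(S)$ without changing~\eqref{eq:primitive2}. We define an operator from sections of $E_\sigma\oplus(\Lambda^2T^*M)^3$ to triples of $1$-forms by
\begin{equation*}
\mathbf F_\sigma(S,Z_1,Z_2,Z_3)=\bigl(F_a(S)+(d^*Z_a)\circ J_*\bigr)_{a=1,2,3}.
\end{equation*}

\subsection{Flexibility}

\begin{lemma}\label{lem:hcsckflex}
For every $\sigma\in\cU$ the operator $\mathbf F_\sigma$ is flexible.
\end{lemma}

\begin{proof}
By~\eqref{eq:Fa}, $\mathbf F_\sigma$ has the form~\eqref{eq:quasilinear}. The $a$-th component of its symbol is
\begin{equation*}
\bigl(\ell(\xi)(B,Z)\bigr)_a=\xi\circ d\Phi_a(B)-(\iota_{\xi^\sharp}Z_a)\circ J_*.
\end{equation*}
The quadratic term does not involve the variables $Z_a$. On $E_\sigma$ it is
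\begin{equation*}
Q(A,\xi\otimes B)_a=\xi\circ d^2(\Phi_a\circ\exp_\sigma)_0(A,B)+\tfrac12\,\Omega_a(B,A)\,\xi.
\end{equation*}
The first summand is symmetric in $A$, $B$. Therefore
\begin{equation}\label{eq:qhk}
q\bigl(\xi,(A,Z),(B,Z')\bigr)_a=\tfrac12\,\Omega_a(B,A)\,\xi.
\end{equation}

Let $\xi\in T^*_xM$ be nonzero and set $u=J_*\xi^\sharp$. As $Z_a$ varies, $(\iota_{\xi^\sharp}Z_a)\circ J_*$ ranges over all covectors vanishing on $u$. So to find the image and the kernel of $\ell(\xi)$ we only need to evaluate it on $u$.

The endomorphism $\zeta=\xi(\cdot)\,u$ is a nonzero nilpotent element of $\mathfrak{sp}(T_xM)$. Put $v=\zeta\cdot\sigma(x)$. Then $v\neq0$. Indeed $\cN$ maps equivariantly to $\Sp(2n,\R)/\operatorname{U}(n)$, and the Lie algebra of a compact stabiliser contains no nonzero nilpotent matrix. By~\eqref{eq:fibremm},
\begin{equation*}
\bigl(\ell(\xi)(B,Z)\bigr)_a(u)=\Tr\bigl(d\Phi_a(B)\,\zeta\bigr)=g_\cN(I_av,B).
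\end{equation*}
The vectors $I_1v$, $I_2v$, $I_3v$ are linearly independent, so $\ell(\xi)$ is onto. This is (F1).

The same formula shows that any $B$ orthogonal to the quaternionic line through $v$ can be completed to an element $(B,Z)$ of $\ker\ell(\xi)$. The orthogonal complement of this line is a quaternionic subspace. It is nonzero because $n(n+1)/2\geq3$. Take a unit vector $A$ in it and set $B=I_bA$. Then
\begin{equation*}
\Omega_a(B,A)=g_\cN(I_aI_bA,A)=-\delta_{ab}.
\end{equation*}
By~\eqref{eq:qhk}, the corresponding value of $q$ has $-\xi/2$ in the $b$-th place and zero in the other two. As $b$ and $\xi$ are arbitrary, (F2) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hcsck}]
The functions $f_a-\mm_a(\sigma_0)$ have zero average. Let $\psi_a$ be the solution of $d^*d\psi_a=f_a-\mm_a(\sigma_0)$ with zero average, and set $\beta_a=d\psi_a\circ J_*$. For every $h$ we have
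\begin{equation}\label{eq:beta}
\int_M\beta_a(X_h)\vol=\int_M\langle d\psi_a,dh\rangle\vol=\int_M\bigl(f_a-\mm_a(\sigma_0)\bigr)h\vol.
\end{equation}
By Theorem~\ref{thm:abstract} and Lemma~\ref{lem:hcsckflex}, for all large $\lambda$ there is a smooth solution $(S_\lambda,Z_\lambda)$ of $\mathbf F_{\sigma_0}(S_\lambda,Z_\lambda)=(\beta_1,\beta_2,\beta_3)$ satisfying~\eqref{eq:interpolation}. Equations~\eqref{eq:primitive2}, \eqref{eq:gauge} and~\eqref{eq:beta} show that $\mm(\exp_{\sigma_0}S_\lambda)=f$. By~\eqref{eq:interpolation}, these points of $\cU$ converge to $\sigma_0$ in $C^\kappa$ for every $\kappa<1/2$.
\end{proof}

\section{The homotopy type of the space of solutions}\label{sec:homotopy}

In this Section we prove Theorem~\ref{thm:homotopy}. The first step is to compare regularity with the surjectivity conditions in Theorem~\ref{thm:abstract}.

\begin{lemma}\label{lem:regular}
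If $J\in\cJ$ is regular, then the linearisation of $\mathbf F_J$ at the origin is onto on smooth sections. Conversely, for any $J\in\cJ$, if the linearisation of $\mathbf F_J$ at a smooth section $(S,\psi)$ maps $C^{1,\gamma}$ onto $C^{0,\gamma}$, then $Je^S$ is regular. The analogous statements hold for $\sigma\in\cU$, $\mathbf F_\sigma$ and $\exp_\sigma S$.
\end{lemma}

\begin{proof}
For a vector field $V$, let $\eta_V$ be the $1$-form on $\cJ$ given by the right hand side of~\eqref{eq:duality}. It vanishes at $J$ exactly when $\Lie_VJ$ is $g_J$-skew. By~\eqref{eq:duality} and~\eqref{eq:FJ},
\begin{equation}\label{eq:pairing}
\int_M\mathbf F_J(S,\psi)(V)\vol=\int_0^1\eta_V(\dot J_t)\,dt+\int_Md\psi(V)\vol,\qquad J_t=Je^{tS}.
\end{equation}
So $V$ annihilates the image of the linearisation $L$ at the origin if and only if $V$ is divergence-free and $\eta_V$ vanishes at $J$. If $J$ is regular, then $L^*$ is injective. Since $LL^*$ is elliptic and self-adjoint, $L$ is onto.

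For the converse, let $V$ be divergence-free. The $2$-form $\frac12\int_M\Tr(\dot JJ\dot J')\vol$ on the space of all almost complex structures is closed and is preserved by the flow of $V$. Its contraction with the vector field $J\mapsto\Lie_VJ$ is therefore closed, and so $\eta_V$ is closed. Differentiating~\eqref{eq:pairing} at $(S,\psi)$ then gives $\eta_V$ at the endpoint $Je^S$, evaluated on the variation of that endpoint. If $\eta_V$ vanishes at $Je^S$, then $V$ annihilates the image of the linearisation at $(S,\psi)$. This image is all of $C^{0,\gamma}$, so $V=0$.

In the hyperk\"ahler case, \eqref{eq:gauge} shows that a triple $(V_1,V_2,V_3)$ annihilates the terms $(d^*Z_a)\circ J_*$ if and only if each $V_a$ is symplectic. For such a triple, by~\eqref{eq:duality2}, its pairing with $\mathbf F_\sigma(S,Z)$ is the integral along $\exp_\sigma(tS)$ of the $1$-form
\begin{equation*}
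\dot\sigma\mapsto\int_Mg_\cN\Bigl(\sum_aI_a\Lie_{V_a}\sigma,\ \dot\sigma\Bigr)\vol.
\end{equation*}
This form is closed, because the flow of $V_a$ preserves the closed $2$-form $\int_M\Omega_a\vol$ on $\cU$. The argument above now applies without change.
\end{proof}

Together with Theorem~\ref{thm:abstract}(iii), the lemma shows that the solutions found in Sections~\ref{sec:ricci} and~\ref{sec:hcsck} are regular. In particular the three spaces in Theorem~\ref{thm:homotopy} are nonempty.

\begin{proof}[Proof of Theorem~\ref{thm:homotopy}]
The space $\cJ$ is contracted onto $J_*$ by the paths $J_*e^{tS}$. The space $\cU$ is contracted onto $(J_*,0)$ by first scaling $\alpha$ to zero and then contracting $\cJ$. Both contractions are defined pointwise on $M$. Parallel transport in the fibres along them identifies each bundle $E_J$, or $E_\sigma$, with a fixed bundle, continuously in $J$ or $\sigma$. With these identifications, a continuous family in $\cJ$ or $\cU$ gives a continuous family of flexible operators.

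Let $P$ be a closed ball of any positive dimension and let $P_0=\partial P$. Consider first a continuous family $J_p$, $p\in P_0$, in the space (i) or (ii). Extend it to a continuous family $J_p\in\cJ$, $p\in P$. In case (i) set $\rho_p=\rho$. In case (ii) the forms $\rho_{J_p}$, $p\in P_0$, lie in the convex set of closed representatives of $2\pi c_1(M,\omega)$ with trace $f$. We extend them to a continuous family $\rho_p$, $p\in P$, in this set.

In both cases $\rho_p-\rho_{J_p}$ is exact, and it vanishes for $p\in P_0$. Let $\beta_p$ be the coexact primitive of $2(\rho_p-\rho_{J_p})$ with respect to $g_{J_*}$. This is a continuous family with $\beta_p=0$ for $p\in P_0$. By Lemma~\ref{lem:regular}, the linearisation of $\mathbf F_{J_p}$ is onto for $p\in P_0$. So Theorem~\ref{thm:abstract} gives a continuous family $(S_{p,t},\psi_{p,t})$ parametrised by
\begin{equation*}
K=(P\times\{1\})\cup(\partial P\times[0,1]),
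\end{equation*}
with $\mathbf F_{J_p}(S_{p,t},\psi_{p,t})=t^2\beta_p$. On $K$ we have $t^2\beta_p=\beta_p$, since either $t=1$ or $\beta_p=0$. By~\eqref{eq:primitive} the structure $J_pe^{S_{p,t}}$ has Chern--Ricci form $\rho_p$, and it is regular by Lemma~\ref{lem:regular}.

The set $K$ is homeomorphic to a ball with boundary $\partial P\times\{0\}$. On this boundary $J_pe^{S_{p,0}}=J_p$ is the given family. Hence the given family is null-homotopic in the space (i) or (ii).

In case (iii) we extend the given family to $\sigma_p\in\cU$, $p\in P$, and define $\beta_p$ from $f-\mm(\sigma_p)$ as in the proof of Theorem~\ref{thm:hcsck}. Again $\beta_p$ is continuous and vanishes for $p\in P_0$. The same argument shows that $(p,t)\mapsto\exp_{\sigma_p}S_{p,t}$ is a null-homotopy through regular solutions of $\mm=f$.
\end{proof}

\end{document}
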